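\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Blow-up for energy-supercritical NLS]
{Finite-time blow-up of infinite-variance nonradial solutions to the
energy-supercritical NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing equation $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on
$\R^d$, $d\geq 3$, for an arbitrary energy-supercritical power
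$p>1+\frac{4}{d-2}$. We prove that every nonzero solution of
nonpositive energy blows up in finite time, forward and backward, and
that its lifespan is bounded by a power of its mass. Neither symmetry
nor finite variance is assumed. At every energy, we also bound the time
averages of $\|\nabla u(t)\|_{L^2}^2$ for global solutions in terms of
the conserved quantities. The proof uses a virial weight that solves an
optimal transport problem and is smoothed separately for each frequency
of the solution.
\end{abstract}

\maketitle

\section{Introduction}

The focusing nonlinear Schr\"odinger equation (NLS) with power $p$ is
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad (x,t)\in\R^{d}\times\R .
\end{equation}
Its critical Sobolev exponent is $s_c=\frac d2-\frac{2}{p-1}$.
Throughout the paper we assume
\begin{equation}\label{E:range}
d\geq 3,\qquad p>1+\frac{4}{d-2},\qquad\text{that is,}\quad s_c>1 .
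\end{equation}
This includes every $p>5$ in 3d, and the cubic equation for $d\geq5$.
A \emph{strong solution} on an interval $I$ is a function
$u\in C(I;H^1\cap L^\infty)$ that solves \eqref{E:NLS} in the sense of
distributions. Strong solutions conserve mass and energy,
$$
M[u]=\|u\|_{L^2}^2,\qquad
E[u]=\frac12\|\nabla u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
$$
When $p$ is an odd integer and $u_0\in H^s$ with $s>s_c$, the local
theory (see Cazenave \cite{C}, Tao \cite{T}) provides a unique $H^s$
solution on a maximal interval $(T_*,T^*)$. It depends continuously on
$u_0$, retains any additional Sobolev regularity, and has
$\|u(t)\|_{H^s}\to\infty$ at a finite endpoint. For $s>d/2$ it is a
strong solution.

For $s_c\geq0$, the virial argument of Vlasov-Petrishchev-Talanov
\cite{VPT} and Glassey \cite{G} shows that negative energy forces
finite-time blow-up if $\|xu_0\|_{L^2}<\infty$. Ogawa-Tsutsumi
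\cite{OT} replaced finite variance by radial symmetry, with a method
that requires $p\leq5$. Martel \cite{M} treated anisotropic versions of
these hypotheses.

With no decay or symmetry, Holmer-Roudenko \cite{HR} proved for the 3d
cubic equation ($s_c=\frac12$) that a solution on the unstable side of
the ground state either blows up in finite time or is global and
unbounded in $H^1$. The negative energy case goes back to
Glangetas-Merle \cite{GM}. Holmer and Roudenko argued that blow-up
should not depend on the decay of the data at spatial infinity, and
conjectured that the second alternative never occurs. Yang \cite{Y}
recently proved their conjecture, and \cite{Y2} covers the range
$0<s_c\leq\frac12$. For odd $p$ with $s_c\geq1$, Du-Wu-Zhang \cite{DWZ}
showed that negative energy solutions blow up in finite \emph{or
infinite} time. As far as we know, this alternative has remained the
best result for general data under \eqref{E:range}.

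We remove the infinite-time alternative for all energy-supercritical
powers.

\begin{theorem}\label{T:main}
Assume \eqref{E:range}. There is $C=C(d,p)$ such that if $u$ is a
nonzero strong solution on an interval $I$ and $E[u]\leq0$, then
$$
|I|\leq C\,M[u]^{1/s_c}.
$$
\end{theorem}

\begin{corollary}\label{C:Hs}
Assume \eqref{E:range}, let $p$ be an odd integer, and let $s>s_c$. If
$0\neq u_0\in H^s$ and $E[u_0]\leq0$, then the solution blows up in
finite forward and finite backward time, and
$T^*-T_*\leq C M[u_0]^{1/s_c}$.
\end{corollary}

The bound is scale invariant and involves nothing about the data except
its mass. The sign condition cannot be relaxed to $E[u_0]\leq\epsilon$.
Indeed, widely spread data of a given mass have small energy and small
$\dot H^{s_c}$ norm, and they give global solutions. By Galilean
invariance one may, as usual, replace $E[u]$ by $E[u]-|P[u]|^2/2M[u]$,
where $P[u]=\I\int\bar u\nabla u$.

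The same proof gives an a priori estimate at every energy. We write
$E_+=\max(E[u],0)$.

\begin{theorem}\label{T:average}
Assume \eqref{E:range}. There are constants $C_0,C$, depending only on
$d$ and $p$, with the following property. Let $\tau=C_0M[u]^{1/s_c}$.
If $u$ is a strong solution on $[t_0-\tau,t_0+2\tau]$, then
$$
\int_{t_0}^{t_0+\tau}\Big(\|\nabla u(t)\|_{L^2}^2
+\|u(t)\|_{L^{p+1}}^{p+1}\Big)\,dt\leq C\big(M[u]+\tau E_+\big).
$$
In particular, no forward global strong solution satisfies
$\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to+\infty$.
\end{theorem}

Theorem \ref{T:average} does not exclude short excursions of
$\|\nabla u(t)\|_{L^2}$ when the energy is positive. We also obtain no
blow-up result for $s_c\leq1$, since the last step of the proof needs
$s_c>1$.

What is the obstacle for large $p$? One would like a bounded vector
field $X$ with $DX=\Id$ wherever the solution is nonlinear. Yang builds
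such a field from one-dimensional marginals of $|u|^2$. A nonlinear bump
of width $r$ has mass about $r^{2s_c}$, so these marginals detect small
bumps only if $2s_c\leq1$. For larger $s_c$, a finite mass can support
an arbitrarily long chain of bumps, and no bounded field has $DX=\Id$
along an unbounded chain. Our argument has three ingredients.

First, we do not ask for $DX=\Id$. The virial identity has a favorable
sign as soon as $DX\leq\Id$ and $\dv X>\frac4{p-1}=d-2s_c$. We show that
for any set of finite $2s_c$-dimensional content there is a bounded
field $X=\nabla a$, with $a$ convex and $D^2a\leq\Id$, whose Hessian on
that set is on average close to the identity in
$d-\lceil 2s_c\rceil+1$ directions. This number exceeds $d-2s_c$. The
function $a$ minimizes a functional that is dual to the Wasserstein
projection in convex order studied by Gozlan-Juillet \cite{GJ}. Yang's
slope-constrained projection is a one-dimensional relative of it. The
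principle that a small set can be crossed by a bounded Lipschitz map in
many directions is familiar from Alberti-Cs\"ornyei-Preiss \cite{ACP}.

Second, our field does not depend on time. It is adapted to the whole
region in which the solution concentrates during a given time interval.
In the spirit of Caffarelli-Kohn-Nirenberg \cite{CKN}, we detect this
region with the time-integrated density
$\int(|\nabla u|^2+|u|^{p+1})\,dt$. If $S$ is the total integral of this
density, then $\|X\|_{L^\infty}\lesssim S^{1/(2s_c)}$. For $s_c>1$ the
exponent is less than $\frac12$, and this leads to a superlinear
differential inequality for $S$.

Third, the field is only Lipschitz, so the term
$\int\Delta(\dv X)|u|^2$ in the virial identity cannot be estimated
directly. We smooth $X$ separately for each Littlewood-Paley piece of
$u$, as in Bony's paraproduct \cite{B}. This makes that term small. It
also creates a nonlinear error, which we show is small too.

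In \S\ref{S:convex} we construct the convex weight. In
\S\ref{S:multiplier} we adapt it to a solution. The virial estimate is
proved in \S\ref{S:virial}, and the results stated above are deduced in
\S\ref{S:blowup}.

\subsection*{Notation}
We set
\begin{equation}\label{E:exponents}
\sigma=\frac2{p-1},\qquad \alpha=2s_c=d-2\sigma,\qquad
\ell=\lceil\alpha\rceil,\qquad k=d-\ell+1 .
\end{equation}
Then $2<\alpha<d$, $\alpha\leq\ell\leq d$ and $k>\frac4{p-1}$. Fix an
even function $0\leq\eta\in C_c^\infty(B(0,1))$ with $\int\eta=1$ that
is positive on $\overline{B(0,1/2)}$, and put
$\eta_r=r^{-d}\eta(\cdot/r)$. Balls are open, $\mathcal M$ is the
Hardy-Littlewood maximal operator, and $\la f,g\ra=\int\bar fg$. For a
symmetric matrix $G$, $\lambda_\ell(G)$ is its $\ell$-th largest
eigenvalue. The constants $c,C$ depend only on $d$, $p$ and fixed
cutoff functions, unless a subscript indicates otherwise.

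\section{Variational construction of a convex weight}\label{S:convex}

Time plays no role in this section.

\begin{proposition}\label{P:convex}
Let $\mu$ be a finite positive measure on $\R^d$ with total mass $S>0$,
and let $R>0$. There is a convex function $a\in C^{1,1}(\R^d)$ with
$$
|\nabla a|\leq R,\qquad 0\leq D^2a\leq\Id,
$$
such that $G=\Id-D^2a$ satisfies, for all $x_0\in\R^d$ and $r>0$,
\begin{equation}\label{E:convex}
\mu(B(x_0,r))\,\big[\lambda_\ell\big(G*\eta_r(x_0)\big)\big]^\ell
\leq CS\Big(\frac rR\Big)^\ell .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\mu$ has compact support. For general $\mu$, apply
that case to the restrictions of $\mu$ to $B(0,n)$ and pass to a locally
uniform limit of the weights.

\medskip\noindent\emph{Step 1. The minimization problem.}
Let $\mathcal A$ be the set of convex $R$-Lipschitz functions $a$ for
which $\frac12|x|^2-a$ is convex. Such functions are $C^{1,1}$ and
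satisfy $0\leq D^2a\leq\Id$. Let $a^*(y)=\sup_x(x\cdot y-a(x))$ be the
Legendre transform. By convex duality, the transforms of the elements of
$\mathcal A$ are exactly the proper lower semicontinuous functions
$\varphi$ such that $\varphi-\frac12|y|^2$ is convex and
$\varphi=+\infty$ for $|y|>R$.

Let $\nu$ be the uniform measure of mass $S$ on $B(0,R)$, and define
$$
\Phi(a)=\int a\,d\mu+\int a^*\,d\nu .
$$
This is finite when $a^*=\frac12|y|^2$ on $\overline{B(0,R)}$. It is
unchanged when a constant is added to $a$, so we may normalize a
minimizing sequence by $a(0)=0$. Then $a^*\geq0$. By Arzel\`a-Ascoli a
subsequence converges locally uniformly. The Legendre transform is lower
semicontinuous under this convergence, so Fatou's lemma shows that the
limit $a$ minimizes $\Phi$ over $\mathcal A$.

\medskip\noindent\emph{Step 2. A competitor.}
Fix $x_0$ and $r$. Translate $x$ and subtract an affine function from
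$a$ so that $x_0=0$, $a(0)=0$ and $\nabla a(0)=0$. These operations only
translate $\mu$ and the ball carrying $\nu$, and they change $\Phi$ by a
constant. Now $0\leq a\leq\frac12|x|^2$, and $z(x)=x-\nabla a(x)$
satisfies $|z(x)|\leq|x|$ and $Dz=G$. Let $\bar z$ be the average of $z$
over $B=B(0,r)$, and put
$$
q(y)=\tfrac12|y|^2+\bar z\cdot y+3r^2,\qquad
\tilde a=\big(\max(a^*,q)\big)^* .
$$
By Step 1, $\tilde a$ is admissible and $\tilde a^*=\max(a^*,q)$. We
have $\tilde a\leq a$ everywhere, while for $x\in B$
$$
\tilde a(x)\leq q^*(x)=\tfrac12|x-\bar z|^2-3r^2\leq-r^2\leq a(x)-r^2 .
$$
Hence $\Phi(a)\leq\Phi(\tilde a)$ implies
\begin{equation}\label{E:compare}
r^2\mu(B)\leq\int(q-a^*)_+\,d\nu .
\end{equation}

\medskip\noindent\emph{Step 3. The support of $(q-a^*)_+$.}
Let $x\in B$ and $y\in\R^d$. Test the definition of $a^*(y)$ at the
point $x+y-\nabla a(x)$ and use $D^2a\leq\Id$. This gives
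$$
a^*(y)\geq x\cdot y-a(x)+\tfrac12|y-\nabla a(x)|^2
\geq\tfrac12|y|^2+z(x)\cdot y-\tfrac12r^2 .
$$
With $f_y(x)=(z(x)-\bar z)\cdot y$, it follows that
$$
q(y)-a^*(y)\leq4r^2-\sup_Bf_y .
$$
Let $\bar G=G*\eta_r(0)$. Since $f_y$ has mean zero on $B$,
$$
|\bar Gy|=\Big|\int f_y\nabla\eta_r\Big|
\leq\frac{C}{r|B|}\int_B|f_y|\leq\frac Cr\,\sup_Bf_y .
$$
Therefore $(q-a^*)_+\leq4r^2$, and $(q-a^*)_+$ vanishes unless
$|\bar Gy|\leq Cr$. If $\lambda=\lambda_\ell(\bar G)>0$, this last
condition confines $\ell$ orthogonal coordinates of $y$ to intervals of
length $Cr/\lambda$. It thus defines a set of $\nu$-measure at most
$CS(r/\lambda R)^\ell$. Inserting this in \eqref{E:compare} gives
\eqref{E:convex}.
\end{proof}

\section{The concentration set and the multiplier}\label{S:multiplier}

In this section and the next, $u$ is a strong solution on $I=[t_1,t_2]$
with $M[u]=1$. Let $0<\delta<\frac1{10}$, to be chosen later. Put
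$\theta=\delta^{2d+1}$ and assume
\begin{equation}\label{E:long}
|I|\geq\theta^{-4/\alpha}.
\end{equation}
Define
$$
d\mu=\Big(\int_I\big(|\nabla u|^2+|u|^{p+1}\big)\,dt\Big)dx,
\qquad S=\mu(\R^d)>0 .
$$
The \emph{concentration radius} at $x$ is
$$
r(x)=\sup\big\{s>0:\ \mu(B(x,s))>\theta^2s^\alpha\big\},
\qquad\sup\emptyset=0 .
$$
It is lower semicontinuous and at most $r_*=(S/\theta^2)^{1/\alpha}$.
Since $\mu$ is absolutely continuous,
\begin{equation}\label{E:stopping}
\mu(B(x,s))\leq\theta^2s^\alpha\quad\text{for }s\geq r(x),
\qquad\text{with equality for }s=r(x).
\end{equation}
We first show that, above this radius, the solution is small in a
scale-invariant sense at \emph{every} time in $I$.

\begin{lemma}\label{L:small}
For all $x\in\R^d$, $t\in I$ and $s>0$ with $s\geq\delta^3r(x)$,
$$
\frac1{|B(x,s)|}\int_{B(x,s)}|u(y,t)|\,dy\leq C\delta\,s^{-\sigma}.
$$
\end{lemma}

\begin{proof}
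Write $B_s=B(x,s)$ and $m(s)=\sup_{t\in I}\|u(t)\|_{L^2(B_s)}$. We claim
that
\begin{equation}\label{E:mass}
m(s)\leq C\theta s^{\alpha/2}\qquad\text{for }s>0,\ s\geq r(x).
\end{equation}
If $s^2\geq|I|$, then $m(s)\leq1\leq\theta s^{\alpha/2}$ by
\eqref{E:long}.

Suppose $s^2<|I|$. Let $\chi$ be a cutoff supported in $B_{2s}$ with
$\chi=1$ on $B_s$ and $|\nabla\chi|\leq C/s$. Local conservation of mass
gives
$$
\Big|\frac d{dt}\|\chi u\|_{L^2}\Big|
\leq\frac Cs\|\nabla u\|_{L^2(B_{2s})}.
$$
Each $t\in I$ lies in an interval $I'\subset I$ of length $s^2$. Hence
$$
\|u(t)\|_{L^2(B_s)}\leq C\mu(B_{2s})^{1/2}
+\frac1{s^2}\int_{I'}\|u(t')\|_{L^2(B_{2s})}\,dt' .
$$
For $b\geq2$, the Poincar\'e inequality on $B_{bs}$ gives
$$
\|u\|_{L^2(B_{2s})}\leq Cbs\|\nabla u\|_{L^2(B_{bs})}
+(2/b)^{d/2}\|u\|_{L^2(B_{bs})}.
$$
Thus $m(s)\leq Cb\,\mu(B_{bs})^{1/2}+(2/b)^{d/2}m(bs)$. Since
$\alpha<d$, we can fix $b$ with $2^{d/2}b^{(\alpha-d)/2}\leq\frac12$. By
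\eqref{E:stopping}, for $s\geq r(x)$,
$$
s^{-\alpha/2}m(s)\leq C\theta+\tfrac12(bs)^{-\alpha/2}m(bs).
$$
Iterating until the radius exceeds $|I|^{1/2}$ proves \eqref{E:mass}.

If $s\geq\delta^3r(x)$, then
$m(s)\leq m(\delta^{-3}s)\leq C\theta\delta^{-3\alpha/2}s^{\alpha/2}
\leq C\delta s^{\alpha/2}$. The lemma follows from Cauchy-Schwarz and
$\alpha-d=-2\sigma$.
\end{proof}

Next we apply Prop. \ref{P:convex} and regularize the weight near the
points of concentration. The decomposition with randomly dilated balls
used below is similar to that of Calinescu-Karloff-Rabani \cite{CKR}.

\begin{proposition}[the multiplier]\label{P:multiplier}
Let $R=\delta^{-2d-1}r_*$. There are a Lipschitz vector field $X$ and a
Borel set $Z\subset\R^d$ with the following properties.
\begin{enumerate}
\item $|X|\leq R$. Almost everywhere, $|DX|\leq C$ and the eigenvalues
of the symmetric part of $DX$ lie in $[-C\delta,1+C\delta]$.
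\item $\mu(Z)\leq C\delta S$.
\item If $x\notin Z$ and $r(x)>0$, then $X$ is smooth near $x$,
$\dv X(x)\geq k-C\delta$, and
$$
|DX(y)-DX(x)|\leq\frac{C|y-x|}{\delta^2r(x)}\qquad\text{for a.e. }y .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a$ and $G$ be given by Prop. \ref{P:convex} for $\mu$ and $R$.

\medskip\noindent\emph{Step 1. Covering.}
Apply the Vitali lemma to the balls $B(x,r(x))$ with $r(x)>0$. We obtain
at most countably many disjoint balls $B(x_i,r_i)$, with $r_i=r(x_i)$,
such that
\begin{equation}\label{E:Vitali}
r(x)>0\quad\Longrightarrow\quad
x\in B(x_i,3r_i)\ \text{ and }\ r(x)\leq2r_i\ \text{ for some }i .
\end{equation}
By \eqref{E:stopping}, $\theta^2\sum r_i^\alpha\leq S$. We may therefore
order the balls so that $r_1\geq r_2\geq\cdots$. Also by
\eqref{E:stopping}, $\sum_i\mu(B(x_i,5r_i))\leq5^\alpha S$. For
$\beta\in[3,4]$ let
$$
Z_\beta=\bigcup_i\big\{x:\ \big||x-x_i|-\beta r_i\big|
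\leq3\delta r_i\big\}.
$$
A given $x$ lies in the $i$-th shell only if $x\in B(x_i,5r_i)$, and
then only for $\beta$ in an interval of length $6\delta$. Hence
$\int_3^4\mu(Z_\beta)\,d\beta\leq C\delta S$. Fix $\beta$ such that
$Z=Z_\beta$ satisfies (2).

\medskip\noindent\emph{Step 2. Definition of $X$.}
The open sets
$$
U_i=B(x_i,\beta r_i)\setminus\bigcup_{n<i}\overline{B(x_n,\beta r_n)}
$$
are disjoint. Choose $\zeta_i\in C_c^\infty(U_i)$ with
$0\leq\zeta_i\leq1$, $|\nabla\zeta_i|\leq C/(\delta r_i)$, and
$\zeta_i=1$ where $\dist(\cdot,U_i^c)\geq2\delta r_i$. With
$s_i=\delta^2r_i$, set
$$
X=\nabla a+\sum_i\zeta_i\,\big(\nabla a*\eta_{s_i}-\nabla a\big).
$$
The terms of the sum have disjoint supports, and
$|\nabla a*\eta_{s_i}-\nabla a|\leq s_i$. So $X$ is Lipschitz and
$|X|\leq R$. Almost everywhere on $U_i$,
$$
DX=(1-\zeta_i)D^2a+\zeta_i\,D^2a*\eta_{s_i}+O(\delta),
$$
and $DX=D^2a$ almost everywhere outside $\bigcup U_i$. This proves (1).

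\medskip\noindent\emph{Step 3. Proof of (3).}
Let $x\notin Z$ and $r(x)>0$. Let $i$ be the first index with
$x\in B(x_i,\beta r_i)$. It exists by \eqref{E:Vitali}, and the ordering
of the radii gives $r(x)\leq2r_i$. For every $n\leq i$, the point $x$ is
at distance more than $3\delta r_n\geq3\delta r_i$ from
$\partial B(x_n,\beta r_n)$. Hence $B(x,3\delta r_i)\subset U_i$, and
$$
X=\nabla a*\eta_{s_i}\quad\text{on }B(x,\delta r_i).
$$
On this ball $|D^2X|\leq C/s_i$. Together with $|DX|\leq C$ and
$s_i\geq\frac12\delta^2r(x)$, this gives the bound on $DX(y)-DX(x)$.

Since $G\geq0$ and $B(x,s_i)\subset B(x_i,5r_i)$, we have the matrix
inequality
$$
G*\eta_{s_i}(x)\leq C\delta^{-2d}\,G*\eta_{10r_i}(x_i).
$$
Now use \eqref{E:convex}, the bound
$\mu(B(x_i,10r_i))\geq\theta^2r_i^\alpha$, and $\alpha\leq\ell$:
$$
\lambda_\ell\big(G*\eta_{10r_i}(x_i)\big)
\leq C\,\frac{r_i}R\Big(\frac{r_*}{r_i}\Big)^{\alpha/\ell}
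\leq C\,\frac{r_*}R=C\delta^{2d+1}.
$$
Therefore $DX(x)=\Id-G*\eta_{s_i}(x)$ is nonnegative and has at least
$d-\ell+1=k$ eigenvalues that are $\geq1-C\delta$. This gives
$\dv X(x)\geq k-C\delta$.
\end{proof}

\section{A frequency-localized virial identity}\label{S:virial}

For a real vector field $Y$, let $\Gamma(Y)=Y\cdot\nabla+\frac12\dv Y$.
This operator is skew-symmetric. Suppose that $Y$ and its derivatives
are smooth and bounded, and that $i\partial_tf+\Delta f+g=0$. The local
virial identity, with summation over $m$ and $n$, is
\begin{equation}\label{E:virial}
\begin{aligned}
\frac d{dt}\I\int\bar f\,Y\cdot\nabla f
={}&2\RE\int\partial_mY_n\,\partial_m\bar f\,\partial_nf
-\frac12\int\Delta(\dv Y)\,|f|^2\\
&-2\RE\la g,\Gamma(Y)f\ra .
\end{aligned}
\end{equation}

Let $P_j$, $j\in\mathbb Z$, be the Fourier multiplier with symbol
$\psi_j(\xi)=\psi(2^{-j}\xi)$. Here $\psi$ is smooth, real, even and
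supported in $\frac12\leq|\xi|\leq2$, and $\sum\psi_j^2=1$ away from the
origin. Let $K\geq1$ be a parameter. For a vector field $X$ and a
function $f$, write
$$
X_j=X*\eta_{K2^{-j}},\qquad f_j=P_jf,\qquad f_j^*=w_j*|f_j|,
$$
where $w_j(y)=2^{jd}(1+2^j|y|)^{-d-1}$. The kernel of $P_j$ is Schwartz
and has mean zero, so
\begin{equation}\label{E:star}
f_j^*\leq C\,w_j*|f|\leq C\mathcal Mf,\qquad
f_j^*\leq C2^{-j}\mathcal M(\nabla f).
\end{equation}

We will apply \eqref{E:virial} to $u_j$ with the field $X_j$ and sum
over $j$. The nonlinear term then differs from the usual one by the
operator
$$
\mathcal Ef=\sum_{j\in\mathbb Z}P_j\Gamma(X_j)P_jf-\Gamma(X)f .
$$
If $X$ is bounded and Lipschitz and $f\in H^1$, the series converges in
$L^2$ by almost orthogonality.

\begin{lemma}\label{L:commutator}
Let $X$ be bounded and Lipschitz with $|DX|\leq C$, and let
$f\in H^1\cap L^{p+1}$.
\begin{enumerate}
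\item $\|\mathcal Ef\|_{L^{p+1}}\leq C_K\|f\|_{L^{p+1}}$.
\item For almost every $x$,
$$
|\mathcal Ef(x)|\leq CK^2\sum_jf_j^*(x).
$$
If in addition $|DX(y)-DX(x)|\leq C|y-x|/\rho$ for some $\rho>0$ and
a.e. $y$, then
$$
|\mathcal Ef(x)|\leq CK^2\sum_j\min\big(1,2^{-j}/\rho\big)f_j^*(x).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By approximation, we may take $X$ and $f$ to be Schwartz. Let
$\zeta$ and $\xi$ be their frequencies. Then $\mathcal Ef$ is the
bilinear multiplier acting on $(X,f)$ with symbol
$i(\xi+\frac12\zeta)\,b(\zeta,\xi)$, where
$$
b(\zeta,\xi)=\sum_j\psi_j(\xi+\zeta)\,\psi_j(\xi)\,
\hat\eta(K2^{-j}\zeta)-1 .
$$
The function $b$ is smooth away from the origin, is invariant under
dyadic dilations, and vanishes when $\zeta=0$. Hence
$b=\sum_m\zeta_mb_m$, where
$$
|\partial^\gamma b_m|\leq C_{K,\gamma}(|\zeta|+|\xi|)^{-1-|\gamma|}.
$$
To see this, take
$b_m=\int_0^1(\partial_{\zeta_m}b)(t\zeta,\xi)\,dt$ for
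$|\zeta|\leq2|\xi|$, take $b_m=b\,\zeta_m/|\zeta|^2$ for
$|\zeta|\geq|\xi|$, and glue with a homogeneous partition of unity.

Thus $\mathcal Ef$ is a finite sum of bilinear multipliers acting on an
entry of $DX$ and on $f$. Their symbols $\mathfrak m$ satisfy
$|\partial^\gamma\mathfrak m|\leq
C_{K,\gamma}(|\zeta|+|\xi|)^{-|\gamma|}$. By the Coifman-Meyer theorem
\cite{CM,MS}, such multipliers map $L^\infty\times L^q$ to $L^q$ for
$1<q<\infty$.

(2) First let $L$ be an affine vector field. Then $L_j=L$, since $\eta$
is even. The commutator $[P_j,\Gamma(L)]$ is the Fourier multiplier with
symbol $\Lambda\psi_j$, where $\Lambda$ is a linear vector field in
$\xi$ that does not depend on $j$. Since
$\sum\psi_j\Lambda\psi_j=\frac12\Lambda\sum\psi_j^2=0$, we obtain
$$
\sum_jP_j\Gamma(L)P_jf=\Gamma(L)f\quad\text{in }L^2_{\rm loc}.
$$
Affine fields form a finite-dimensional space. At almost every $x$ we
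may therefore use this identity with $L$ equal to the tangent field of
$X$ at $x$. For this choice, $\Gamma(L)f(x)=\Gamma(X)f(x)$. With $Y=X-L$
we get
$$
|\mathcal Ef(x)|\leq\sum_j|P_j\Gamma(Y_j)f_j(x)| .
$$
If $h_j$ is the kernel of $P_j$, integration by parts gives
\begin{equation}\label{E:kernel}
P_j\Gamma(Y_j)f_j(x)=\int\Big(\nabla h_j(x-y)\cdot Y_j(y)
-\tfrac12h_j(x-y)\dv Y_j(y)\Big)f_j(y)\,dy .
\end{equation}
Put $D=|y-x|+K2^{-j}$. Let $\omega=1$ in the first case and
$\omega=\min(1,D/\rho)$ in the second. Since $Y(x)=0$, we have
$|DY_j(y)|\leq C\omega$ and $|Y_j(y)|\leq CD\omega$. Both bounds now
follow from the rapid decay of $h_j$ and $\nabla h_j$.
\end{proof}

We can now prove the main estimate. Write
$$
A(t)=\|\nabla u(t)\|_{L^2}^2,\qquad V(t)=\|u(t)\|_{L^{p+1}}^{p+1}.
$$

\begin{proposition}[virial estimate]\label{P:virial}
There are $C_0,C_1$, depending only on $d$ and $p$, such that the
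following holds. Let $u$ be a strong solution on $I=[t_1,t_2]$, with
$M[u]=1$ and $|I|\geq C_0$. Then $S=\int_I(A+V)\,dt$ satisfies
\begin{equation}\label{E:key}
S\leq C_1E_+|I|+C_1\sum_{i=1,2}
\min\Big(S^{1/\alpha}A(t_i)^{1/2},\ S^{2/\alpha}A(t_i)\Big).
\end{equation}
\end{proposition}

\begin{proof}
We will fix $K$ large, then $\delta$ small, and then take
$C_0=\theta^{-4/\alpha}$, so that \eqref{E:long} holds. Let $X$, $Z$ and
$R$ be as in Prop. \ref{P:multiplier}. Define
$$
J(t)=\sum_{2^{-j}\leq R}\I\int\bar u_j\,X_j\cdot\nabla u_j\,dx .
$$
We have $|X_j|\leq R$, and $\|u_j\|_{L^2}\leq2R\|\nabla u_j\|_{L^2}$ for
each $j$ in the sum. Hence
\begin{equation}\label{E:Jbound}
|J(t)|\leq\min\big(RA(t)^{1/2},\ 2R^2A(t)\big).
\end{equation}

Let $F=|u|^{p-1}u$, which belongs to $C(I;L^2)$. Apply \eqref{E:virial}
with $f=u_j$, $g=P_jF$ and $Y=X_j$, integrate over $I$, and sum over
$2^{-j}\leq R$.

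By Prop. \ref{P:multiplier}(1) and $\eta\geq0$, the symmetric part of
$DX_j$ is at most $(1+C\delta)\Id$. Moreover,
$|\Delta\dv X_j|\leq CK^{-2}4^j$. The first two terms in
\eqref{E:virial} therefore contribute at most
$(2+C\delta+CK^{-2})\int_IA\,dt$. Also,
$$
2\RE\la F,\Gamma(X)u\ra=\frac{p-1}{p+1}\int(\dv X)|u|^{p+1}.
$$
With $\mathcal L=\sum_{2^{-j}>R}P_j\Gamma(X_j)P_j$, we obtain
\begin{equation}\label{E:summed}
\begin{aligned}
J(t_2)-J(t_1)\leq{}&2\int_IA\,dt
-\frac{p-1}{p+1}\int_I\!\int(\dv X)|u|^{p+1}\\
&+C(\delta+K^{-2})S
+2\int_I\!\int|u|^p\big(|\mathcal Eu|+|\mathcal Lu|\big).
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 1. Scales above the concentration radius.}
Suppose $2^{-j}\geq\delta^3r(x)$. Decomposing $w_j$ into dyadic annuli
and using Lemma \ref{L:small}, we get
$w_j*|u|(x)\leq C\delta2^{j\sigma}$. By \eqref{E:star},
$$
u_j^*(x)\leq C\min\big(\delta2^{j\sigma},\
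2^{-j}\mathcal M(\nabla u)(x)\big).
$$
We sum the two geometric series, as in Hedberg's inequality \cite{He}.
Put $\epsilon=\delta^{(p-1)/(p+1)}$, and note that
$\frac1{1+\sigma}=\frac{p-1}{p+1}$ and
$\frac\sigma{1+\sigma}=\frac2{p+1}$. The result is
\begin{equation}\label{E:Hedberg}
\sum_{2^{-j}\geq\delta^3r(x)}u_j^*(x)\leq C\epsilon\,H(x,t),
\qquad H=\big(\mathcal M(\nabla u)\big)^{2/(p+1)} .
\end{equation}
By the maximal theorem, $\|H\|_{L^{p+1}(\R^d\times I)}^{p+1}\leq CS$.

\medskip\noindent\emph{Step 2. The main nonlinear term.}
On the set $\{r=0\}$, the sum in \eqref{E:Hedberg} runs over all $j$.
There $|u|\leq\sum|P_j^2u|\leq C\epsilon H$ almost everywhere, so
$$
\int_I\int_{\{r=0\}}|u|^{p+1}\leq C\epsilon S .
$$
We have $\dv X\geq k-C\delta$ on $\{r>0\}\setminus Z$. We also have
$|\dv X|\leq C$ almost everywhere and $\mu(Z)\leq C\delta S$. Since
$\delta\leq\epsilon$,
\begin{equation}\label{E:mainterm}
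\int_I\!\int(\dv X)|u|^{p+1}\geq k\int_IV\,dt-C\epsilon S .
\end{equation}

\medskip\noindent\emph{Step 3. The error terms.}
If $2^{-j}>R$, then $|X_j|\leq2^{-j}$ and $|DX_j|\leq C$. Formula
\eqref{E:kernel}, with $X_j$ in place of $Y_j$, gives
$|P_j\Gamma(X_j)u_j|\leq Cu_j^*$. Since $R\geq r(x)$ for all $x$,
\eqref{E:Hedberg} yields $|\mathcal Lu|\leq C\epsilon H$.

Let $x\notin Z$. If $r(x)=0$, the first bound in Lemma
\ref{L:commutator}(2) and \eqref{E:Hedberg} give
$|\mathcal Eu|\leq CK^2\epsilon H$. If $r(x)>0$, the second bound
applies with $\rho=\delta^2r(x)$, by Prop. \ref{P:multiplier}(3). We
split the sum at $2^{-j}=\delta^3r(x)$. By \eqref{E:star},
$$
\sum_{2^{-j}<\delta^3r(x)}\frac{2^{-j}}{\delta^2r(x)}\,u_j^*(x)
\leq C\delta\,\mathcal Mu(x),
$$
and the remaining terms are covered by \eqref{E:Hedberg}. In both cases,
$$
|\mathcal Eu|\leq CK^2\epsilon\,(\mathcal Mu+H)
\qquad\text{a.e. outside }Z .
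$$
H\"older's inequality and the maximal theorem now give
$$
\int_I\!\int|u|^p|\mathcal Lu|
+\int_I\!\int_{Z^c}|u|^p|\mathcal Eu|\leq CK^2\epsilon S .
$$
On $Z$ we use Lemma \ref{L:commutator}(1) instead:
$$
\int_I\!\int_Z|u|^p|\mathcal Eu|
\leq\mu(Z)^{\frac p{p+1}}\,\|\mathcal Eu\|_{L^{p+1}(\R^d\times I)}
\leq C_K\,\delta^{\frac p{p+1}}S\leq C_K\epsilon S .
$$

\medskip\noindent\emph{Step 4. Choice of the parameters.}
By \eqref{E:exponents}, the number $\kappa=\frac{(p-1)k-4}{p+3}$ is
positive. The definition of the energy gives
$$
2A-\frac{(p-1)k}{p+1}V=(4+2\kappa)E[u]-\kappa(A+V).
$$
Combining this with \eqref{E:summed}, \eqref{E:mainterm} and Step 3, we
find
$$
J(t_2)-J(t_1)\leq(4+2\kappa)E[u]\,|I|
-\big(\kappa-CK^{-2}-C_K\epsilon\big)S .
$$
Choose $K$ so that $CK^{-2}\leq\kappa/4$, and then $\delta$ so that
$C_K\epsilon\leq\kappa/4$. Both choices depend only on $d$ and $p$. In
particular $R=CS^{1/\alpha}$, and \eqref{E:key} follows from
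\eqref{E:Jbound}.
\end{proof}

\section{Blow-up and the a priori bound}\label{S:blowup}

The scaling $u\mapsto\lambda^\sigma u(\lambda x,\lambda^2t)$ preserves
\eqref{E:NLS} and multiplies the mass by $\lambda^{-\alpha}$. The
conclusions of Theorems \ref{T:main} and \ref{T:average} are invariant
under it, so we may assume $M[u]=1$. After a translation in time, set
$$
S(\tau)=\int_{-\tau}^\tau(A+V)\,dt .
$$
This function is $C^1$, is positive for $\tau>0$, and satisfies
$S'(\tau)\geq A(\tau)+A(-\tau)$. Although the multiplier depends on the
time interval, the constants in \eqref{E:key} do not. Hence, whenever
$\tau\geq C_0/2$ and $u$ is defined on $[-\tau,\tau]$,
\begin{equation}\label{E:ODE}
S\leq2C_1E_+\tau+C\min\big(S^{1/\alpha}(S')^{1/2},\ S^{2/\alpha}S'\big).
\end{equation}
Let $\gamma=1-\frac2\alpha=1-\frac1{s_c}$. The assumption $s_c>1$ means
exactly that $\gamma>0$.

\begin{proof}[Proof of Theorem \ref{T:main}]
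Suppose $E[u]\leq0$ and $u$ is defined on $[-T,T]$, with $T>C_0$. It
suffices to bound $T$. The second bound in \eqref{E:ODE} says that
$(S^{2/\alpha})'\geq c$ on $[C_0/2,C_0]$. Therefore $S(C_0)\geq c$.

The first bound in \eqref{E:ODE} says that $S'\geq cS^{1+\gamma}$, that
is, $(S^{-\gamma})'\leq-c$. Integrating over $[C_0,T]$ gives
$$
c\,(T-C_0)\leq S(C_0)^{-\gamma}\leq C ,
$$
which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:average}]
Translate time so that the interval of integration is $[-C_0/2,C_0/2]$.
Then $u$ is defined on $[-3C_0/2,3C_0/2]$. If
$S(C_0/2)\leq6C_1C_0E_+$, there is nothing to prove.

Otherwise, for $C_0/2\leq\tau\leq3C_0/2$, the term $2C_1E_+\tau$ in
\eqref{E:ODE} is at most $S(\tau)/2$. So $(S^{-\gamma})'\leq-c$ on this
interval. Integration gives $S(C_0/2)^{-\gamma}\geq cC_0$, and hence
$S(C_0/2)\leq C$. The last assertion of the theorem follows because the
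bound is uniform in $t_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Hs}]
Since $s>s_c>1$, we have $H^s\subset H^1\cap L^{p+1}$, so the energy is
continuous on $H^s$. Also $E[\lambda u_0]<0$ for every $\lambda>1$.
Hence $u_0$ is the $H^s$ limit of Schwartz data of negative energy.

Let $I$ be a compact subinterval of $(T_*,T^*)$ containing $0$. By
continuous dependence, the solutions with these data exist on $I$ once
the data are close enough to $u_0$. By persistence of regularity, they
are strong solutions there. Theorem \ref{T:main} applies to them, and in
the limit $|I|\leq CM[u_0]^{1/s_c}$.
\end{proof}

\begin{thebibliography}{VPT}

\bibitem[ACP]{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss,
\emph{Differentiability of Lipschitz functions, structure of null sets,
and other problems}, Proc. ICM 2010, Vol. III, 1379--1394.

\bibitem[B]{B} J.-M. Bony, \emph{Calcul symbolique et propagation des
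singularit\'es pour les \'equations aux d\'eriv\'ees partielles non
lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.

\bibitem[CKN]{CKN} L. Caffarelli, R. Kohn and L. Nirenberg,
\emph{Partial regularity of suitable weak solutions of the Navier-Stokes
equations}, Comm. Pure Appl. Math. 35 (1982), 771--831.

\bibitem[CKR]{CKR} G. Calinescu, H. Karloff and Y. Rabani,
\emph{Approximation algorithms for the 0-extension problem}, SIAM J.
Comput. 34 (2005), 358--372.

\bibitem[C]{C} T. Cazenave, \emph{Semilinear Schr\"odinger equations},
Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem[CM]{CM} R. Coifman and Y. Meyer, \emph{Au del\`a des
op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57, 1978.

\bibitem[DWZ]{DWZ} D. Du, Y. Wu and K. Zhang, \emph{On blow-up criterion
for the nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst.
36 (2016), 3639--3650; arXiv:1309.6782.

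\bibitem[F]{Y2} \emph{Finite-time blowup for focusing nonlinear
Schr\"odinger equations with $0<s_c\le1/2$}, preprint,
arXiv:2612.14554.

\bibitem[GM]{GM} L. Glangetas and F. Merle, \emph{A geometrical approach
of existence of blow up solutions in $H^1$ for nonlinear Schr\"odinger
equation}, preprint, Univ. Pierre et Marie Curie, 1995.

\bibitem[G]{G} R. Glassey, \emph{On the blowing up of solutions to the
Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18
(1977), 1794--1797.

\bibitem[GJ]{GJ} N. Gozlan and N. Juillet, \emph{On a mixture of Brenier
and Strassen theorems}, Proc. London Math. Soc. 120 (2020), 434--463.

\bibitem[He]{He} L. I. Hedberg, \emph{On certain convolution
inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem[HR]{HR} J. Holmer and S. Roudenko, \emph{Divergence of
infinite-variance nonradial solutions to the 3d NLS equation}, Comm.
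Partial Differential Equations 35 (2010), 878--905; arXiv:0906.0203.

\bibitem[M]{M} Y. Martel, \emph{Blow-up for the nonlinear Schr\"odinger
equation in nonisotropic spaces}, Nonlinear Anal. 28 (1997), 1903--1908.

\bibitem[MS]{MS} C. Muscalu and W. Schlag, \emph{Classical and
multilinear harmonic analysis, Vol. II}, Cambridge Univ. Press, 2013.

\bibitem[OT]{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$
solution for the nonlinear Schr\"odinger equation}, J. Differential
Equations 92 (1991), 317--330.

\bibitem[T]{T} T. Tao, \emph{Nonlinear dispersive equations: local and
global analysis}, CBMS 106, Amer. Math. Soc., 2006.

\bibitem[VPT]{VPT} S. N. Vlasov, V. A. Petrishchev and V. I. Talanov,
\emph{Averaged description of wave beams in linear and nonlinear media
(the method of moments)}, Radiophys. Quantum Electron. 14 (1971),
1062--1070.

\bibitem[Y]{Y} B. Yang, \emph{Finite-time blowup for the 3D focusing
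cubic nonlinear Schr\"odinger equation}, preprint, arXiv:2611.40675.

\end{thebibliography}

\end{document}
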